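# Soliton resolution for the focusing mKdV and cubic NLS equations with arbitrary $L^2$ data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution for the focusing modified Korteweg–de Vries and cubic Schrödinger equations on the line, for every initial datum in $L^2(\mathbb R)$. No decay, smallness or spectral hypothesis is made. As $t\to\infty$, the solution equals an explicit superposition of solitons, breathers and bound states of these, plus a remainder. The remainder tends to zero in the uniformly local $L^2$ norm, and in $L^\infty$ for $H^1$ data. Infinitely many eigenvalues, multiple eigenvalues and arbitrary spectral singularities are allowed. We also find the asymptotic distribution of mass among velocities, and we settle the asymptotic stability of mKdV breathers of any velocity under unweighted perturbations.

## 1. Introduction and results

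We consider complex-valued solutions of

$$q_t+q_{xxx}+6|q|^2q_x=0,\tag{mKdV}$$

$$iq_t+q_{xx}+2|q|^2q=0.\tag{NLS}$$

For real $q$, (mKdV) is the equation $u_t+(u_{xx}+u^3)_x=0$ for $u=\sqrt2\,q$. For both equations, the solution map extends from Schwartz data to a continuous map $\mathbb R\times L^2\to L^2$ [Ts, HKV]. This is what we mean by a solution.

### 1.1. Previous results

*Orbital stability.* Alejo and Muñoz [AM1, AM2] proved orbital stability of mKdV breathers. Semenov [Se] proved it for sums of solitons and breathers with at most one nonpositive velocity. Koch and Tataru [KT2] proved it for all multisolitons of both equations in $H^s$, $s>-1/2$.

*Asymptotic stability without weights.* This is known for mKdV solitons and their sums [MM, MMT], and for breathers of positive velocity [AM2]. The proofs use the fact that these objects move away from the radiation. This fails for NLS solitons and for breathers moving to the left. The general problem for breathers is recorded as open in [Se].

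*Soliton resolution.* This was proved by Borghese, Jenkins and McLaughlin [BJM] for (NLS), and by Chen and Liu [CL] for real (mKdV). Both works give rates and the leading term of the radiation. Both require data in a weighted space and generic spectrum, meaning finitely many simple eigenvalues and no spectral singularities. Some nongeneric cases are treated in [Ka, WCF]. Even Schwartz data can have infinitely many eigenvalues [Zh], and long-time behaviour for nongeneric data is Problem 8 in Deift's list [De].

For the Benjamin–Ono equation, an explicit solution formula recently gave soliton resolution for decaying data [GGM], and asymptotics along each ray for $L^2$ data [BKV].

Here we remove both the weights and the genericity for (mKdV) and (NLS).

### 1.2. Spectral data

Write $z=\xi+i\eta$. Set

$$\begin{aligned}&\Omega(z)=4z^3,&&v(z)=4\eta^2-12\xi^2&&\text{for (mKdV)},\\ &\Omega(z)=2z^2,&&v(z)=-4\xi&&\text{for (NLS)}.\end{aligned}$$

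We call $v(z)$ the *velocity* of $z$. The phase $\theta=zx+t\Omega(z)$ satisfies $\operatorname{Im}\theta=\eta(x-v(z)t)$. For real $s$ we have $v(s)=-\Omega'(s)$.

The Zakharov–Shabat system is

$$\psi_x=(-iz\sigma+Q)\psi,\qquad \sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix}.\tag{1.1}$$

The following facts are proved in Section 2. For $q\in L^2$ and $z\in\mathbb C_+$, there are solutions $e^{\pm izx}m_\pm(x,z)$ of (1.1) with $m_-(-\infty,z)=e_1$ and $m_+(+\infty,z)=e_2$. Put
$$a(z)=a_q(z)=\det(m_-,m_+).$$
The zeros of $a$ are the *eigenvalues*. An eigenvalue has a multiplicity $N(z)$, and a *norming constant* $c(z)\ne0$ defined by
$$m_-(x,z)=c(z)e^{2izx}m_+(x,z).$$
Listing the eigenvalues $z_j$ with multiplicity,

$$a(z)=\prod_j\frac{z-z_j}{z-\bar z_j}\ \exp\Big(\frac i2\int_{\mathbb R}\frac{d\nu(s)}{s-z}\Big)\tag{1.2}$$

for a finite positive measure $\nu$, which need not be absolutely continuous. We extend $\nu$ to $\overline{\mathbb C_+}$ by adding $\sum_j4\operatorname{Im}z_j\,\delta_{z_j}$. Its total mass is then $\|q\|_2^2$.

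Let $Z\subset\mathbb C_+$ be a bounded set with $\sum_{z\in Z}\operatorname{Im}z<\infty$, and let $c:Z\to\mathbb C\setminus\{0\}$. There is a unique $\Phi[Z,c]\in L^2$ with norming constants $c$ and
$$a(z)=b_Z(z):=\prod_{w\in Z}\frac{z-w}{z-\bar w}.$$
For finite $Z$ it is the classical multisoliton. A one-point set gives a soliton. A pair $\{z,-\bar z\}$ with conjugate norming constants gives a real mKdV breather.

### 1.3. The asymptotic state

Fix $q_0\in L^2$, with data $a,\nu,N,c$. To each eigenvalue $z$ attach $N(z)$ *particles* $(z,p)$, $0\le p<N(z)$. The *label* of a particle is the pair

$$\big(v(z),d_p(z)\big),\qquad d_p(z)=\frac{N(z)-1-2p}{2\operatorname{Im}z}.$$

Let $\Gamma\subset\mathbb R^2$ be the set of labels, ordered lexicographically. For $\gamma=(v_0,d)\in\Gamma$, put
$$X_\gamma(t)=v_0t+d\log t,$$
and let $Z_\gamma$ be the set of eigenvalues that have a particle with label $\gamma$. This set is bounded.

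We factor $a=a_\gamma^-\,b_{Z_\gamma}\,a_\gamma^+$, with both $a_\gamma^\pm$ of the form (1.2), as follows.

- The factor $a^+_\gamma$ receives the particles with label $>\gamma$, and the part of $\nu|_{\mathbb R}$ on $\{v>v_0\}$.
- The factor $a^-_\gamma$ receives the particles with label $<\gamma$, and the part of $\nu|_{\mathbb R}$ on $\{v<v_0\}$.
- An atom of $\nu$ at a real point of velocity $v_0$ is shared: $a^+_\gamma$ receives the fraction $\beta=\frac12$, and $a^-_\gamma$ receives $1-\beta$.

We call $\gamma$ *exceptional* if the equation is (mKdV), $v_0=0$ and $\nu(\{0\})>0$. In this case only, we allow $\beta$ to be a function $\beta_\gamma(t)\in[0,1]$.

If $(z,p)$ has label $\gamma$, put $p'=N(z)-1-p$. Then $a_\gamma^+$ and $a^-_\gamma$ vanish at $z$ to orders exactly $p$ and $p'$. For $t\ge1$ define

$$c_\gamma(t,z)=(-1)^p\,c(z)\,e^{2it\Omega(z)}\,\big[2it(v_0+\Omega'(z))\big]^{p'-p}\ \frac{\partial_z^{p}a^+_\gamma(z)}{\partial_z^{p'}a^-_\gamma(z)},\tag{1.3}$$

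$$\Phi_\gamma(t)=\Phi[Z_\gamma,c_\gamma(t,\cdot)].$$

The number $v(z)+\Omega'(z)$ equals $-8\eta^2+24i\xi\eta$ for (mKdV) and $4i\eta$ for (NLS). It is therefore nonzero on $\mathbb C_+$.

If all eigenvalues are simple, there is one label for each soliton velocity, and $c_\gamma=c\,e^{2it\Omega}a^+_\gamma/a^-_\gamma$.

### 1.4. Results

**Theorem 1 (soliton resolution).** *Let $q$ solve (mKdV) or (NLS) with $q(0)=q_0\in L^2(\mathbb R)$. For a suitable choice of $\beta_\gamma(t)$ at the exceptional labels, if there are any, write*
$$q(t)=\sum_{\gamma\in\Gamma}\Phi_\gamma(t)+r(t).$$
*The series converges absolutely and uniformly in $(t,x)$, and the following hold as $t\to+\infty$.*

*(a) $\displaystyle\sup_{x_0\in\mathbb R}\|r(t)\|_{L^2(x_0,x_0+1)}\to0$.*

*(b) If $q_0\in H^1$, then $\|r(t)\|_{L^\infty(\mathbb R)}\to0$.*

*(c) For each $\gamma$, the family $\{\Phi_\gamma(t,\cdot+X_\gamma(t)):t\ge1\}$ is precompact in $L^2$, and $(q-\Phi_\gamma)(t,\cdot+X_\gamma(t))\to0$ in $L^2_{\rm loc}$.*

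*If $\gamma=(v_0,0)$ is not exceptional, then $\Phi_\gamma$ is an exact solution. For real solutions of (mKdV), every $\Phi_\gamma$ is real.*

The next theorem locates all of the mass, including that of the radiation.

**Theorem 2.** *For every bounded continuous function $f$,*
$$\lim_{t\to+\infty}\int f(x/t)\,|q(t,x)|^2dx=\int_{\overline{\mathbb C_+}}f(v(z))\,d\nu(z).$$

**Corollary 3.** *A solution tends to zero in the uniformly local $L^2$ norm if and only if $q_0$ has no eigenvalues.*

**Corollary 4 (asymptotic stability for mKdV).** *Let $P=\Phi[Z,c]$ be a real multisoliton made of finitely many solitons and breathers, with distinct velocities of arbitrary signs. For every small $\varepsilon>0$ there is $\delta>0$ with the following property.*

*Let $q_0$ be real with $\|q_0-P\|_2<\delta$. Then each $z\in Z$ lies within $\varepsilon$ of a simple eigenvalue $\tilde z$ of $q_0$, and the rest of $\overline{\mathbb C_+}$ has $\nu$-measure less than $\varepsilon$. For $\gamma=(v(\tilde z),0)$ and every $R$,*
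$$\|q(t)-\Phi_\gamma(t)\|_{L^2(|x-v(\tilde z)t|\le R)}\to0.$$
*Here $\Phi_\gamma(t)$ is a single soliton or breather, provided none of the remaining small eigenvalues has velocity exactly $v(\tilde z)$.*

The last proviso cannot be dropped; see Section 5.

To our knowledge, Theorem 1 is new even for Schwartz data, and even for small $H^1$ data. We do not obtain a rate or a pointwise formula for $r(t)$. The usual radiation asymptotics do not hold throughout $L^2$, since some $L^2$ solutions decay anomalously slowly [BM]. We also do not determine $\beta_\gamma(t)$ at exceptional labels. It changes each norming constant only by a factor bounded above and below.

### 1.5. Method

We classify all limits of $q(t_n,\cdot+x_n)$ with $t_n\to\infty$. This follows the spirit of the Liouville theorems of Martel and Merle [MM], and of the theorems of Remling and Kotani on reflectionless limits [Re, Ko]. There are two main steps.

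1. A monotonicity formula for $\log|m_\pm|$, modelled on the mass monotonicity in [MM, MMT], shows that all the spectrum of a limit has one velocity.
2. A Wronskian argument, of the type used for the polynomial $abc$ theorem, excludes real atoms. Padé approximation of the exponential then resolves multiple eigenvalues.

The logarithmic trajectories were known for pure multipole solutions [ZS, Sc].

We quote the following classical facts [ZS, FT].

- The Lax pair of Section 3, for Schwartz solutions.
- For finite $Z$ and any nonzero constants $c$, there is a Schwartz potential $\Phi$ with $a=b_Z$ and norming constants $c$. It satisfies
$$\int\big(|\Phi'|^2-|\Phi|^4\big)dx=\frac{16}3\sum_{z\in Z}\operatorname{Im}(z^3).\tag{1.4}$$

We also use the factorization theory of bounded analytic functions in a half-plane [dB, Ch. 1].

## 2. The Zakharov–Shabat system with an $L^2$ potential

Throughout, $M=\|q\|_2^2$.

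### 2.1. Jost solutions

The equations for $m_+=(f,g)^T$ are

$$f(x)=-\int_x^\infty e^{2iz(x'-x)}q\,g\,dx',\qquad g(x)=1+\int_x^\infty\bar q f\,dx'.\tag{2.1}$$

Young's inequality gives $\|f\|_{L^2(X,\infty)}\le(2\eta)^{-1}\|q\|_{L^2(X,\infty)}\|g\|_\infty$. So (2.1) is a contraction for $g\in C_b[X,\infty)$ when $X$ is large, and the solution extends to $\mathbb R$ by (1.1). It is analytic in $z$ and jointly continuous in $(x,z,q)$.

Any solution $\psi$ with $e^{-izx}\psi$ bounded near $+\infty$ is a multiple of $e^{izx}m_+$, because the determinant of the two is constant and tends to zero. The function $m_-$ is treated symmetrically.

From (1.1),

$$\partial_x|m_+|^2=4\eta|m_{+,1}|^2,\qquad\partial_x|m_-|^2=-4\eta|m_{-,2}|^2.\tag{2.2}$$

Hence $0<|m_\pm|\le1$ and $|a|\le1$. By (2.1), $m_{+,1}$ then tends to zero at both ends of the line, and so does $m_{-,2}$. Evaluating the determinant at $\mp\infty$ and using (2.1) again, we get

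$$\begin{gathered}m_+(-\infty,z)=a(z)e_2,\qquad m_-(+\infty,z)=a(z)e_1,\\ |m_{+,2}-1|,\ |m_{-,1}-1|,\ |a-1|\le\frac M{2\eta}.\end{gathered}\tag{2.3}$$

Let $K_yq(x)=2y\int_x^\infty e^{-2y(x'-x)}q(x')dx'$. This is the Fourier multiplier with symbol $2y/(2y-i\omega)$. It maps $L^2$ into $H^1$, tends strongly to the identity as $y\to\infty$, and satisfies $\operatorname{Re}\int\bar qK_yq=M-\|q-K_yq\|_2^2$.

At $z=iy$, (2.1) and (2.3) give

$$2y\,m_{+,1}(\cdot,iy)\to-q,\qquad 2y\,m_{-,2}(\cdot,iy)\to-\bar q\qquad\text{in }L^2,\tag{2.4}$$

$$2y\big(1-m_{+,2}(x,iy)\big)=\int_x^\infty\bar q\,K_yq\,dx'+O(M^2/y).\tag{2.5}$$

Letting $x\to-\infty$,

$$\|q-K_yq\|_2^2=M-2y\operatorname{Re}(1-a(iy))+O(M^2/y).\tag{2.6}$$

Thus $a$ determines $M$. Moreover, on a set of potentials with the same $a$, we have $\|q-K_yq\|_2\to0$ uniformly. **Such a set is therefore precompact in $L^2_{\rm loc}$.** This use of $a$ comes from [KVZ, KT1, HKV].

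### 2.2. Spectral measures and atoms

Let $\mathcal S$ be the class of analytic functions $f$ on $\mathbb C_+$ with $|f|\le1$ and $|f(z)-1|\le C_f/\eta$. By canonical factorization, $-\log|f|$ is the sum of three nonnegative terms: the Green potential of the zeros, a multiple of $\eta$, and a Poisson integral $\frac12\int\eta|s-z|^{-2}d\nu_f(s)$. Extend $\nu_f$ by giving each zero $z_j$ the mass $4\operatorname{Im}z_j$.

Since $-y\log|f(iy)|$ is bounded for large $y$, the multiple of $\eta$ vanishes, and $\nu_f$ is finite by Fatou's lemma. The zeros have bounded imaginary parts, so dominated convergence gives

$$\nu_f(\overline{\mathbb C_+})=\lim_{y\to\infty}-2y\log|f(iy)|.\tag{2.7}$$

So $f$ has the form (1.2) and is determined by $\nu_f$. Also $\nu_{fg}=\nu_f+\nu_g$. By (2.3), (2.6) and (2.7), $a_q\in\mathcal S$ and its measure has mass $M$.

Fix $s\in\mathbb R$ and put $\zeta=-1/(z-s)$. The half-plane $D_h=\{\operatorname{Im}\zeta>h\}$, $h>0$, is a disc of diameter $1/h$ in the $z$ variable, tangent to $\mathbb R$ at $s$. For $f$ bounded and analytic on some $D_h$, let
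$$\alpha(f)=\liminf_{\eta\downarrow0}\big(-\eta\log|f(s+i\eta)|\big).$$
This is minus the mean type of $f$ in the variable $\zeta$. For $f\not\equiv0$ it is finite and nonnegative, it is additive on products, and
$$|f|\le\Big(\sup_{D_h}|f|\Big)\,e^{-\alpha(f)(\operatorname{Im}\zeta-h)}\quad\text{on }D_h.$$
For $f\in\mathcal S$ we have $\alpha(f)=\frac12\nu_f(\{s\})$. See [dB, §§9–10]. We use two consequences.

- **(M1)** We have $\alpha(f)\ge\alpha_0$ if and only if $f=O(e^{-\alpha_0\operatorname{Im}\zeta})$. By Cauchy's estimate, this property passes to $df/d\zeta$ on $D_{h+1}$.
- **(M2)** If the $f_n$ are uniformly bounded on a fixed $D_h$, converge pointwise to $f$, and satisfy $\alpha(f_n)\ge\alpha_0$, then $\alpha(f)\ge\alpha_0$.

**Lemma 2.1.** *Fix $q\in L^2$, $x,s\in\mathbb R$ and a sign. Then $\alpha(\ell\, m_\pm(x,\cdot))=0$ for all row vectors $\ell$ outside a proper subspace.*

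*Proof.* By (M1), the $\ell$ with $\alpha(\ell m_+)>0$ form a subspace. Suppose it is the whole space. Then $|m_+(x,z)|=O(e^{-\alpha_0\operatorname{Im}\zeta})$ for some $\alpha_0>0$.

By (2.2), $|\partial_x\log|m_+||\le2\eta$, so the same estimate holds at every point $x'$. But $m_{+,2}(x',\cdot)$ is the function $a$ of the potential $q\mathbf 1_{[x',\infty)}$. Hence $\alpha_0\le\frac12\int_{x'}^\infty|q|^2$, which is false for large $x'$. The other sign is symmetric. ∎

### 2.3. Weak limits and multisolitons

**Lemma 2.2.** *Suppose $q_n\rightharpoonup\phi$ in $L^2$ and $a_{q_n}\to a$ pointwise. Along a subsequence, there are $a_\pm\in\mathcal S$ such that*
$$m_\pm(x,z;q_n)\to a_\pm(z)\,m_\pm(x,z;\phi)$$
*locally uniformly on $\mathbb R\times\mathbb C_+$, and $a=a_-a_\phi a_+$.*

*Proof.* The functions $m_\pm(\cdot,\cdot;q_n)$ are bounded by $1$. They are locally equicontinuous by (1.1) and Cauchy's estimates. So a subsequence converges locally uniformly.

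Passing to the limit in the integrated form of (1.1) shows that the limits, multiplied by $e^{\pm izx}$, solve the system with potential $\phi$. Being bounded, the limits have the stated form, with $a_\pm$ analytic. Letting $x\to\pm\infty$ in the bounds inherited from (2.2) and (2.3) gives $a_\pm\in\mathcal S$. Taking determinants gives the factorization. ∎

**Lemma 2.3.** *The potential $\Phi=\Phi[Z,c]$ of Section 1.2 exists and is unique. It satisfies*
$$\|\Phi\|_2^2=4\sum_Z\operatorname{Im}z,\qquad\|\Phi\|_\infty\le2\sum_Z\operatorname{Im}z,\qquad\|\Phi\|_{H^1}\le C(Z).$$
*Suppose that $\sum_{Z_n}\operatorname{Im}z\to\sum_Z\operatorname{Im}z$, and that each $z\in Z$ lies in $Z_n$ for large $n$, with $c_n(z)\to c(z)$. Then $\Phi[Z_n,c_n]\to\Phi[Z,c]$ in $L^2$.*

*Proof.* *Uniqueness.* Fix $x$, and let $Y=(m_-,m_+)$ for a potential with data $(Z,c)$. Almost everywhere on $\mathbb R$, the boundary values of $Y$ have columns of norm at most $1$ and determinant of modulus $1$. They are thus unitary, so $\|Y\|\le1$ on $\mathbb C_+$.

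Let $\tilde Y$ come from a second such potential. At $z\in Z$, both matrices have kernel spanned by $(1,-c(z)e^{2izx})^T$, and this kernel contains the range of $\operatorname{adj}Y$. Hence $U=\tilde Y\operatorname{adj}(Y)/b_Z$ is bounded and analytic. Its boundary values are unitary, so $\|U\|\le1$. Since $\det U=1$, the matrix $U(z)$ is unitary for every $z$. An analytic unitary function is constant, and $U(iy)\to I$. So $\tilde Y=Y$, and the potentials agree by (1.1).

*Convergence.* We have $b_{Z_n}\to b_Z$. Let $\phi$ be a weak limit point of $\Phi[Z_n,c_n]$. Lemma 2.2 gives $b_Z=a_-a_\phi a_+$, and for $z\in Z$,
$$a_-(z)\,m_-(x,z;\phi)=c(z)e^{2izx}a_+(z)\,m_+(x,z;\phi).$$
If one of $a_\pm(z)$ vanished, both would, contradicting the simplicity of the zero of $b_Z$. Thus $\nu_{a_\pm}=0$, so $a_\pm=1$ and $\phi$ has data $(Z,c)$. The $L^2$ norms converge, so the convergence is strong.

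*Existence.* Apply the last argument to finite truncations of $Z$.

*Bounds.* The eigenvalues of $Y^*Y$ lie in $[|b_Z|^2,1]$. Its off-diagonal entry therefore satisfies $|m_-^*m_+|\le\frac12(1-|b_Z|^2)$. Take $z=iy$ and multiply by $y$. By (2.3) and (2.4), $y\,m_-^*m_+\to-\Phi$ in $L^2$. The right side tends to $2\sum_Z\operatorname{Im}z$, which proves the $L^\infty$ bound. Together with (1.4), this bounds the truncations uniformly in $H^1$. ∎

## 3. Two consequences of the Lax pair

For a Schwartz solution $q$, system (1.1) is compatible with $\psi_t=V\psi$, where
$$V_{\rm NLS}=-2iz^2\sigma+2zQ+i\sigma(Q_x-Q^2),$$
$$V_{\rm mKdV}=2zV_{\rm NLS}+2Q^3-Q_{xx}+[Q_x,Q].$$
Write $m_\pm(t,x,z)=m_\pm(x,z;q(t))$. The functions $\psi_\pm=e^{\pm i\theta}m_\pm$ solve both equations, and $a$ is conserved. By continuity, $a$ is also conserved for $L^2$ solutions.

Let $\psi\ne0$ solve both equations, and put
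$$S=\frac{|\psi_1|^2-|\psi_2|^2}{|\psi|^2},\qquad w=\frac{\psi_1\bar\psi_2}{|\psi|^2}.$$
We claim that

$$\partial_x\log|\psi|=\eta S,\qquad(\partial_t+v(z)\partial_x)\log|\psi|=\eta\,(F_0+\partial_xF_1),\tag{3.1}$$

where

$$|F_0|\le24|z|\,|q||w|+8\eta\,|q||w|+6|q|^2,\qquad|F_1|\le4|q||w|.\tag{3.2}$$

To check this, note that the coefficients of the powers of $z$ in (1.1) and in $V$ are anti-Hermitian. This gives the first identity. For (NLS) it also gives
$$\partial_t\log|\psi|=S\operatorname{Im}\Omega-4\eta\operatorname{Im}(q\bar w),$$
so we may take $F_0=-4\operatorname{Im}(q\bar w)$ and $F_1=0$.

For (mKdV) it gives
$$\partial_t\log|\psi|=S\operatorname{Im}\Omega-16\xi\eta\operatorname{Im}(q\bar w)-4\eta\operatorname{Re}(q_x\bar w)-2\eta|q|^2S.$$
By (1.1), $w_x=-2i\xi w-qS-2\eta Sw$. Use this to move the derivative off $q$. The result is (3.1) with
$$F_0=-24\xi\operatorname{Im}(q\bar w)-8\eta S\operatorname{Re}(q\bar w)-6|q|^2S,\qquad F_1=-4\operatorname{Re}(q\bar w).$$

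Only $q$ itself, and none of its derivatives, appears in (3.2). Fix a smooth $\chi\ge0$ supported in $[1,2]$, with $\int\chi=1$ and $|\chi'|\le C\sqrt\chi$.

**Lemma 3.1 (transfer matrix).** *Let $q$ be an $L^2$ solution. For each $(t,x)$ there is a matrix function $T(t,x,\cdot)$, analytic on $\mathbb C_+$ and bounded on bounded subsets of $\mathbb C_+$, such that*
$$e^{\pm i\theta}m_\pm(t,x,z)=T(t,x,z)\,m_\pm(0,0,z).$$

*Proof.* For a Schwartz solution, let $T$ be the simultaneous fundamental matrix with $T(0,0,z)=I$. For $|z|\le R$, (3.1) and (3.2) give
$$\big|\partial_x\log|\psi|\big|\le R,\qquad\Big|\frac d{dt}\int\chi\log|\psi|\,dx\Big|\le C(R,M).$$
Hence $\|T\|\le\exp\big(C(R,M)(1+|t|+|x|)\big)$. For an $L^2$ solution, approximate by Schwartz solutions and apply Montel's theorem. ∎

In particular, the norming constants evolve as $c(z)e^{2it\Omega(z)}$. By Lemma 2.3, $\Phi[Z,ce^{2it\Omega}]$ is therefore the solution with datum $\Phi[Z,c]$.

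Put $h_\pm=-\log|m_\pm|\ge0$.

**Lemma 3.2 (monotonicity).** *Let $q$ be an $L^2$ solution, and let $\delta,R>0$. There is $C=C(\delta,R,M)$ such that, for $z\in\mathbb C_+$ with $|z|\le R$ and for $t\ge1/\delta$,*
$$\begin{aligned}h_+(t,x,z)&\le h_+(0,\delta t,z)+C\eta&&\text{if }x\ge(v(z)+3\delta)t,\\ h_-(t,x,z)&\le h_-(0,-\delta t,z)+C\eta&&\text{if }x\le(v(z)-3\delta)t.\end{aligned}$$

*Proof.* By continuity we may assume that $q$ is Schwartz. Write $v=v(z)$ and take $\psi=\psi_+$. Then $h_+=-\log|\psi|-\eta(x-vt)$, so
$$\partial_xh_+=-2\eta\frac{|\psi_1|^2}{|\psi|^2}\le-2\eta|w|^2,\qquad(\partial_t+v\partial_x)h_+=-\eta(F_0+\partial_xF_1).$$
Fix $t$, put $L=\delta t\ge1$, and define
$$I(\tau)=\frac1L\int\chi\Big(\frac{x-(v+\delta)\tau}L\Big)h_+(\tau,x,z)\,dx.$$
Integrating by parts and using (3.2),
$$\begin{aligned}L\,I'(\tau)&=\int\Big[\chi\,(\delta\,\partial_xh_+-\eta F_0)+\frac\eta L\chi'F_1\Big]dx\\&\le\eta\int\Big[-2\delta\chi|w|^2+C\sqrt\chi\,|w||q|+C|q|^2\Big]dx\le C\eta.\end{aligned}$$
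So $I(t)\le I(0)+C\eta/\delta$.

Since $h_+$ is nonincreasing in $x$, we have $I(0)\le h_+(0,L,z)$, and $h_+(t,x,z)\le I(t)$ for $x\ge(v+3\delta)t$. This proves the first inequality.

For the second, use $\partial_xh_-\ge2\eta|w|^2$ and the weight $\chi\big(((v-\delta)\tau-x)/L\big)$. ∎

## 4. Classification of limits

Fix an $L^2$ solution $q$. Let $t_n\to+\infty$ and $x_n\in\mathbb R$ be arbitrary. All the potentials $q(t_n,\cdot+x_n)$ have the same function $a$. By Section 2.1 and Lemma 2.2, we may pass to a subsequence along which

$$\begin{gathered}x_n/t_n\to v_0\in[-\infty,\infty],\qquad q(t_n,\cdot+x_n)\to\phi\ \text{ in }L^2_{\rm loc},\\ m_\pm(t_n,x+x_n,z)\to a_\pm(z)\,m_\pm(x,z;\phi),\qquad a=a_-a_\phi a_+.\end{gathered}\tag{4.1}$$

We write $\nu_\pm$ and $\nu_\phi$ for the measures of these three factors.

### 4.1. The limit has one velocity

**Proposition 4.1.** *The measure $\nu_++\nu_\phi$ vanishes on $\{v<v_0\}$, and $\nu_-+\nu_\phi$ vanishes on $\{v>v_0\}$. In particular, $\nu_\phi$ is carried by $\{v=v_0\}$, and $\phi=0$ if $v_0=\pm\infty$.*

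*Proof.* Each point of $\overline{\mathbb C_+}$ with $v<v_0$ has a bounded relative neighbourhood $D$ on which $v+4\delta<v_0$, for some $\delta>0$. For $z\in D\cap\mathbb C_+$, apply Lemma 3.2 at $(t_n,x+x_n)$. Since $h_+(0,\delta t_n,z)\to0$, we obtain
$$-\log|a_+(z)m_+(x,z;\phi)|\le C\eta\qquad\text{for all }x.$$
Let $x\to-\infty$. By (2.3),
$$-\log|a_+(z)a_\phi(z)|\le C\eta\qquad\text{on }D\cap\mathbb C_+.$$
So $a_+a_\phi$ has no zeros in $D$. The Poisson integral of its real measure is $O(\eta)$ on $D$, so that measure vanishes on $D\cap\mathbb R$. The other statement is symmetric. ∎

For the rest of this section, $v_0$ is finite. Put
$$\theta_n=zx_n+t_n\Omega(z),\qquad E_n=e^{2i\theta_n},\qquad\Theta=v_0z+\Omega(z),\qquad m^0_\pm=m_\pm(0,0,\cdot).$$
Take a unit row vector $\ell$ and a unit column vector $k$. Cramer's rule says
$$a\,k=\det(k,m_+^0)\,m^0_-+\det(m_-^0,k)\,m_+^0.$$
Apply $e^{i\theta_n}\ell\,T(t_n,x_n,\cdot)$ to this identity. By Lemma 3.1,

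$$A_n+E_nB_n=a\,\tau_n,\tag{4.2}$$

where each $\tau_n$ is analytic and bounded on bounded subsets of $\mathbb C_+$, and
$$A_n=\ell m_-(t_n,x_n,\cdot)\det(k,m^0_+),\qquad B_n=\ell m_+(t_n,x_n,\cdot)\det(m^0_-,k).$$
We have $|A_n|,|B_n|\le1$, and locally uniformly on $\mathbb C_+$,

$$\begin{aligned}A_n&\to A=a_-\cdot\ell m_-(0,\cdot;\phi)\cdot\det(k,m_+^0),\\ B_n&\to B=a_+\cdot\ell m_+(0,\cdot;\phi)\cdot\det(m_-^0,k).\end{aligned}\tag{4.3}$$

No bound on $\tau_n$ uniform in $n$ will be needed.

### 4.2. Real atoms

At most two real points have velocity $v_0$.

**Proposition 4.2.** *Let $s\in\mathbb R$ with $v(s)=v_0$.*

*(a) We have $\nu_\phi(\{s\})=0$. Consequently $\nu_\phi(\mathbb R)=0$.*

*(b) If $\Omega''(s)\ne0$ and $x_n-v_0t_n=O(\log t_n)$, then $\nu_+(\{s\})=\nu_-(\{s\})=\frac12\nu(\{s\})$.*

*Proof.* We use $\zeta$, $D_h$ and $\alpha$ from Section 2.2, and a dot denotes $d/d\zeta$. By Lemma 2.1 we can choose $\ell,k$ so that $\alpha(A)=\alpha(a_-)$ and $\alpha(B)=\alpha(a_+)$.

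Write $f\sim0$ if $f$ is bounded and analytic on some $D_h$ and $\alpha(f)\ge\alpha(a)$. By (M1), this property is preserved by sums, by multiplication by bounded analytic functions, and by $d/d\zeta$. Equation (4.2) gives

$$A_n+E_nB_n\sim0.\tag{4.4}$$

Differentiate, and subtract $2i\dot\theta_n$ times (4.4):

$$\dot A_n-2i\dot\theta_nA_n+E_n\dot B_n\sim0.\tag{4.5}$$

On $D_1$, the functions $A_n,B_n,\dot A_n,\dot B_n$ are bounded by $1$, by Cauchy's estimate in $\zeta$. Also $\dot\theta_n/t_n\to\dot\Theta$ uniformly there. The function $\dot\Theta=(z-s)^2\Theta'(z)$ is a nonzero polynomial in $z$, so $\alpha(\dot\Theta)=0$.

(a) Multiply (4.5) by $B_n$ and subtract $\dot B_n$ times (4.4). This eliminates $E_n$:
$$\dot A_nB_n-A_n\dot B_n-2i\dot\theta_nA_nB_n\sim0.$$
After division by $t_n$, the left side is uniformly bounded on $D_1$ and converges to $-2i\dot\Theta AB$. By (M2), $\dot\Theta AB\sim0$. Hence
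$$\alpha(a_-)+\alpha(a_+)\ge\alpha(a)=\alpha(a_-)+\alpha(a_\phi)+\alpha(a_+),$$
and so $\alpha(a_\phi)=0$.

(b) We have $\Theta'(s)=0\ne\Theta''(s)$. So there is a holomorphic coordinate $u=(z-s)+O((z-s)^2)$ near $s$, real on $\mathbb R$, in which $\Theta=\Theta(s)+\frac12\Theta''(s)u^2$.

Let $\iota$ be the reflection $u\mapsto-\bar u$, and put $f^\dagger(z)=\overline{f(\iota z)}$. Then $\Theta^\dagger=\Theta$. The reflection preserves $\operatorname{Im}(-1/u)$, and $-1/u=\zeta+O(1)$. So $\iota$ changes $\operatorname{Im}\zeta$ by $O(1)$, and (M1) gives $\alpha(f^\dagger)=\alpha(f)$.

Let
$$G_n=E_nE_n^\dagger=\exp\big(2i(x_n-v_0t_n)(z-\overline{\iota z})\big).$$
On $D_h$ we have $|z-\overline{\iota z}|\le C/h$. Thus $|G_n|^{\pm1}\le t_n^{1/2}$ on $D_h$, for a large fixed $h$.

Reflecting (4.4) and multiplying by $E_n$ gives $E_nA_n^\dagger+G_nB_n^\dagger\sim0$. Subtract $\dot B_n$ times this from $A^\dagger_n$ times (4.5):
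$$\dot A_nA_n^\dagger-2i\dot\theta_nA_nA_n^\dagger-G_n\dot B_nB_n^\dagger\sim0.$$
Divide by $t_n$ and apply (M2). We get $\dot\Theta AA^\dagger\sim0$, that is, $2\alpha(a_-)\ge\alpha(a)$.

The same argument, starting from $B_n+E_n^{-1}A_n\sim0$, gives $2\alpha(a_+)\ge\alpha(a)$. Since $\alpha(a_-)+\alpha(a_+)=\alpha(a)$, both are equalities. ∎

### 4.3. Eigenvalues

We need two elementary facts about the exponential. Let $P,R$ be polynomials, not both zero, with $\deg P\le j$ and $\deg R\le l$. Here $j,l\ge-1$, and degree $\le-1$ means the zero polynomial.

**(P1)** *The function $P(u)-R(u)e^u$ vanishes at $0$ to order at most $j+l+1$.*

Indeed, it is a nonzero solution of $\partial_u^{j+1}(\partial_u-1)^{l+1}y=0$.

**(P2)** *If $j,l\ge0$ and the order is $j+l+1$, then $(P,R)$ is a multiple of the Padé pair*
$$\Big(\int_0^\infty(\tau+u)^j\tau^le^{-\tau}d\tau,\ \int_0^\infty\tau^j(\tau-u)^le^{-\tau}d\tau\Big),$$
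*whose leading coefficients are $l!$ and $(-1)^lj!$.*

For this pair, $P-Re^u=-\int_{-u}^0(\tau+u)^j\tau^le^{-\tau}d\tau$, which has the required order. Uniqueness up to a multiple follows from (P1).

**Proposition 4.3.** *Let $z_0$ be an eigenvalue of $q_0$ of multiplicity $N$, with $v(z_0)=v_0$. Let $p_\pm$ be the order of $a_\pm$ at $z_0$, and put*
$$\lambda_n=2it_n\Theta'(z_0),\qquad\omega_n=\lambda_n^{p_--p_+}E_n(z_0).$$
*Then one of the following holds.*

*(I) $p_-+p_+=N-1$. Then $z_0$ is a simple eigenvalue of $\phi$, with norming constant*
$$c_\phi(z_0)=(-1)^{p_+}c(z_0)\,\frac{\partial_z^{p_+}a_+(z_0)}{\partial_z^{p_-}a_-(z_0)}\,\lim_{n\to\infty}\omega_n.\tag{4.6}$$
*In particular, this limit exists and is nonzero.*

*(II) $p_-+p_+=N$. Then $a_\phi(z_0)\neq0$. Moreover, $\omega_n=o(t_n)$ if $p_-\ge1$, and $1/\omega_n=o(t_n)$ if $p_+\ge1$.*

*Proof.* Recall that $\Theta'(z_0)\ne0$. Choose $\ell,k$ so that the four factors in (4.3) other than $a_\pm$ are nonzero at $z_0$.

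By Hurwitz's theorem, on a small disc about $z_0$ we can write $A_n=P_nf_n$ and $B_n=R_ng_n$. Here $P_n,R_n$ are monic polynomials of degrees $p_-,p_+$ whose roots tend to $z_0$. The functions $f_n,g_n$ converge uniformly to zero-free functions $f,g$.

Substitute $z=z_0+u/\lambda_n$, and put $\tilde P_n=\lambda_n^{p_-}P_n$ and $\tilde R_n=\lambda_n^{p_+}R_n$. These are monic polynomials in $u$ whose roots are $o(t_n)$. So their subleading coefficients are $o(t_n)$. Equation (4.2) says that
$$\tilde P_n(u)-\kappa_n\tilde R_n(u)\,\mathcal E_n(u)$$
vanishes to order at least $N$ at $u=0$, where
$$\kappa_n=-\omega_n\frac{g_n(z_0)}{f_n(z_0)},\qquad\mathcal E_n(u)=\frac{(E_ng_n/f_n)(z_0+u/\lambda_n)}{(E_ng_n/f_n)(z_0)}.$$
Since $\theta_n/t_n\to\Theta$, we have $\mathcal E_n(u)\to e^u$ locally uniformly.

Divide the pair $(\tilde P_n,\kappa_n\tilde R_n)$ by the largest modulus $L_n$ of its coefficients. Note that $L_n\ge\max(1,|\kappa_n|)$. Every limit point $(P,R)$ of the normalized pairs is nonzero, and $P-Re^u$ vanishes to order at least $N$. By (P1), $p_-+p_+\ge N-1$. Also $p_-+p_+\le N$, because $a=a_-a_\phi a_+$.

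Suppose $p_-+p_+=N-1$. By (P2), every limit point is a multiple of the Padé pair. Comparing leading coefficients,
$$\kappa_n\to(-1)^{p_+}\frac{p_-!}{p_+!}.$$
At $z_0$ we have $m^0_-=c(z_0)m^0_+$ and $m_-(0,z_0;\phi)=c_\phi(z_0)m_+(0,z_0;\phi)$. So (4.3) gives
$$\frac{g(z_0)}{f(z_0)}=-\frac{p_-!}{p_+!}\ \frac{\partial_z^{p_+}a_+(z_0)}{\partial_z^{p_-}a_-(z_0)}\ \frac{c(z_0)}{c_\phi(z_0)}.$$
The last two formulas give (4.6).

Suppose $p_-+p_+=N$. Assume that $p_-\ge1$ and $|\kappa_n|\ge\varepsilon t_n$ along a subsequence. Then the top two coefficients of $\tilde P_n/L_n$ tend to zero. A limit point has $\deg P\le p_--2$ and $\deg R\le p_+$, contradicting (P1).

Assume instead that $p_+\ge1$ and $1/|\kappa_n|\ge\varepsilon t_n$ along a subsequence. Then the top two coefficients of $\kappa_n\tilde R_n/L_n$ tend to zero, and we reach the same contradiction. Since $|\kappa_n|$ and $|\omega_n|$ are comparable, (II) follows. ∎

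## 5. Proofs of the main results

### Proof of Theorem 1

**Step 1: the functions $\Phi_\gamma$.** By Lemma 2.3,

$$\sum_\gamma\sup_t\|\Phi_\gamma(t)\|_\infty\le2\sum_j\operatorname{Im}z_j\le M/2.\tag{5.1}$$

This gives the absolute and uniform convergence of the series.

The translate $\Phi_\gamma(t,\cdot+X_\gamma(t))$ has norming constants $c_\gamma(t,z)e^{2izX_\gamma(t)}$. Since $p'-p=2d\operatorname{Im}z$, their moduli do not depend on $t$ for fixed $\beta$. They are positive and continuous in $\beta\in[0,1]$. A diagonal argument and Lemma 2.3 give the precompactness in (c).

For nonexceptional $\gamma$ with $d=0$, the constant $c_\gamma(t,z)$ is a fixed multiple of $e^{2it\Omega(z)}$. So $\Phi_\gamma$ is a solution, by the remark after Lemma 3.1.

Finally, $m_\pm(x,z;\bar q)=\overline{m_\pm(x,-\bar z;q)}$. For a real solution of (mKdV), it follows that $Z_\gamma$ is invariant under $z\mapsto-\bar z$, and that (1.3) satisfies $c_\gamma(t,-\bar z)=\overline{c_\gamma(t,z)}$. By uniqueness, $\Phi_\gamma$ is real.

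**Step 2: the limit along $X_\gamma$.** Fix $\gamma=(v_0,d)$. Take any $t_n\to\infty$, put $x_n=X_\gamma(t_n)$, and pass to a subsequence as in (4.1). By Propositions 4.1 and 4.2(a), $\nu_\phi$ is carried by the eigenvalues of velocity $v_0$.

Let $z_0$ be such an eigenvalue of $q_0$. Write $\eta=\operatorname{Im}z_0$ and $d_p=d_p(z_0)$; note that $d_p$ decreases in $p$. We have
$$|\omega_n|=\text{const}\cdot t_n^{\,p_--p_+-2\eta d}.$$

- In case (I) of Proposition 4.3, the exponent must vanish. This says $d=d_{p_+}$.
- In case (II), the exponent is $N-2p_+-2\eta d$. It is less than $1$ if $p_+\le N-1$, which says $d>d_{p_+}$. It is greater than $-1$ if $p_+\ge1$, which says $d<d_{p_+-1}$.

In both cases,
$$p_+=\#\{p:d_p>d\},\qquad p_-=\#\{p:d_p<d\},$$
and case (I) occurs exactly when $z_0\in Z_\gamma$.

Combining this with Propositions 4.1 and 4.2(b) gives
$$a_\phi=b_{Z_\gamma},\qquad a_\pm=a^\pm_\gamma.$$
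If $\gamma$ is exceptional, this holds with some value $\beta\in[0,1]$, since only the atom at $s=0$ is left undetermined.

By (4.6) and (1.3), the norming constants of $\phi$ are the limits of $c_\gamma(t_n,z)e^{2izx_n}$. Lemma 2.3 gives $\Phi_\gamma(t_n,\cdot+x_n)\to\phi$ in $L^2$. Since the sequence $t_n$ was arbitrary, this proves (c) for nonexceptional $\gamma$.

For exceptional $\gamma$, choose $\beta_\gamma(t)$ to minimize
$$\beta\mapsto\big\|e^{-|x|}(q-\Phi_\gamma)(t,x+X_\gamma(t))\big\|_{L^2_x}.$$
This function is continuous on $[0,1]$ by Lemma 2.3. We have just shown that every sequence of times has a subsequence along which the minimum tends to zero. So (c) holds in this case too.

**Step 3: there are no other limits.** Take arbitrary $(t_n,x_n)$ as in (4.1), and suppose $\phi\ne0$. Then $\nu_\phi\neq0$. By Propositions 4.1 and 4.2(a), $v_0$ is finite and $\phi$ has an eigenvalue $z_0$ of velocity $v_0$.

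Case (I) of Proposition 4.3 applies, so $\log|\omega_n|$ is bounded. This means
$$x_n=v_0t_n+d_{p_+}(z_0)\log t_n+O(1).$$
Thus $x_n-X_\gamma(t_n)$ is bounded for some $\gamma\in\Gamma$.

**Step 4: proof of (a).** Suppose that $\|r(t_n)\|_{L^2(J_n)}\ge\varepsilon$, where $t_n\to\infty$ and $J_n=(x_n,x_n+1)$. Pass to a subsequence as in (4.1). Distinct trajectories $X_\gamma$ separate from each other. After a further extraction, $|x_n-X_\gamma(t_n)|\to\infty$ for every $\gamma$, with at most one exception $\gamma_0$, for which the difference is bounded.

For $\gamma\ne\gamma_0$, precompactness gives $\|\Phi_\gamma(t_n)\|_{L^2(J_n)}\to0$. By (5.1) and dominated convergence, the sum of these norms tends to zero.

If $\gamma_0$ exists, then $\|(q-\Phi_{\gamma_0})(t_n)\|_{L^2(J_n)}\to0$ by (c). If it does not, then $\|q(t_n)\|_{L^2(J_n)}\to0$ by Step 3. Either way we have a contradiction.

**Step 5: proof of (b).** For $q_0\in H^1$, conservation of mass and of $\int(|q_x|^2-|q|^4)$ bounds $q(t)$ in $H^1$. Each $\Phi_\gamma(t)$ is bounded in $H^1$ by Lemma 2.3. Together with (5.1), this shows that the functions $r(t,\cdot)$ are uniformly equicontinuous on $\mathbb R$. So (a) implies (b). ∎

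### Proof of Theorem 2

Let $v_0\in\mathbb R$ satisfy $\nu(\{v=v_0\})=0$. Let $a_>$ be the factor of $a$ whose measure is $\nu|_{\{v>v_0\}}$.

For $x_n=v_0t_n$, Proposition 4.1 forces $\phi=0$ and $a_+=a_>$. Hence, for each $y>0$,
$$m_{+,2}(t,v_0t,iy)\to a_>(iy)\qquad(t\to\infty).$$
By (2.3), (2.5) and (2.6),
$$-2y\log|m_{+,2}(t,x,iy)|=\int_x^\infty|q(t)|^2dx'+o(1)\qquad(y\to\infty),$$
uniformly in $(t,x)$. Let $t\to\infty$ and then $y\to\infty$, using (2.7). We obtain
$$\int_{v_0t}^\infty|q(t)|^2dx\to\nu(\{v>v_0\}).$$
This holds for all but countably many $v_0$, and both $|q(t)|^2dx$ and $\nu$ have total mass $M$. The asserted weak convergence follows. ∎

### Proofs of the corollaries

If there are no eigenvalues, Theorem 1(a) gives decay. Otherwise, Theorem 1(c) shows that $q$ approaches, locally along $X_\gamma$, an $L^2$-precompact family of fixed positive mass. This proves Corollary 3.

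For Corollary 4, note that $a_{q_0}\to b_Z$ locally uniformly as $q_0\to P$ in $L^2$. By Hurwitz's theorem, there is exactly one eigenvalue $\tilde z$ near each $z\in Z$, and it is simple. By the symmetry $z\mapsto-\bar z$, imaginary eigenvalues stay imaginary and symmetric pairs stay symmetric. The velocities of the different solitons and breathers stay distinct.

The remaining $\nu$-measure is $\|q_0\|_2^2-4\sum\operatorname{Im}\tilde z$, which tends to zero with $\delta$. Now apply Theorem 1(c). If no other eigenvalue has velocity $v(\tilde z)$, then $Z_\gamma=\{\tilde z,-\bar{\tilde z}\}$. ∎

**The proviso in Corollary 4 is necessary.** Take a breather of velocity $v_0\le0$. Add a pair $\{w,-\bar w\}$ with $v(w)=v_0$ and norming constants $1$. Such $w$ exist with $\operatorname{Im}w$ arbitrarily small. By Lemma 2.3, the resulting real potentials converge to the breather in $L^2$ as $\operatorname{Im}w\to0$.

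For each of these solutions, every limit point along $x=v_0t$ has four eigenvalues, so none is a breather. Thus an arbitrarily small perturbation can stay bound to a breather of nonpositive velocity forever. Corollary 4 shows that this is the only obstruction to asymptotic stability.
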